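\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\agot}{\mathfrak{a}}
\newcommand{\db}{\bar\partial}
\newcommand{\iL}{\sqrt{-1}\,\Lambda}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Prescribed mean curvature and convexity\\ for holomorphic vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
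We determine which Hermitian endomorphisms occur, up to isometry, as the mean curvature of a metric on a given holomorphic vector bundle over a compact complex manifold. The criterion compares integrals of eigenvalues with degrees of subsheaves. From it we derive a convexity theorem for the orbits of the complex gauge group, and a Kazdan--Warner type theorem for Hermitian--Yang--Mills tensors of any signature.
\end{abstract}

\tableofcontents

\section{Introduction}

In the symplectic approach to a holomorphic vector bundle $E$ over a compact K\"ahler manifold, $E$ is an orbit of the complex gauge group, and the moment map is the mean curvature $K_H=\iL F_H$ of a Hermitian metric $H$ \cite{AB83,Don85}. The Donaldson--Uhlenbeck--Yau theorem decides whether the image of this orbit contains a scalar endomorphism. In finite dimension one knows much more: the whole image of a projective orbit closure is described by a convex polytope \cite{Mum84,Bri87}.

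This article solves the corresponding problem for bundles: {\em which endomorphisms are mean curvatures of metrics on $E$?} We work over a compact connected complex manifold $X$ with a Gauduchon metric $\omega$. Every Hermitian metric is conformal to such a metric \cite{Gau77}, and a conformal change only multiplies $K_H$ by a positive function, so this is no restriction.

Let $r$ be the rank of $E$. Let $\Ebb$ be a smooth Hermitian bundle, smoothly isomorphic to $E$, and let $P$ be a smooth self-adjoint endomorphism of $\Ebb$. We say that $E$ {\em realizes} $P$ if there are a smooth metric $H$ on $E$ and a smooth isometry $g:(E,H)\to\Ebb$ such that
$$
g\,K_H\,g^{-1}=P .
$$
Equivalently, $\iL F_A=P$ for an integrable unitary connection $A$ on $\Ebb$ whose holomorphic structure is isomorphic to $E$.

\medskip

The article is arranged as follows. Section~\ref{sec:stability} attaches a notion of stability to each non-increasing vector of $\R^r$, and derives the necessary conditions from the Chern--Weil formula.

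In Section~\ref{sec:shifted}, we shift the Hermitian--Einstein equation by gradients of finite-dimensional Kempf--Ness functions, with weights given by the gaps between the eigenvalues of $P$. The solution is a metric whose mean curvature lies, at each point, in the convex hull of the conjugacy class of $P$.

In Section~\ref{sec:weak}, we pass from the convex hull to the conjugacy class itself. Rapidly oscillating conjugates of $P$ converge weakly to the mean curvature just found, and weak convergence turns out to be enough for solving the equation exactly.

Section~\ref{sec:image} contains the proofs of the main results, which we now state\footnote{Integrals and degrees are normalized so that $\deg E=\int_X\tr K_H$.}.

\bigskip

{\bf Theorem A.} \ {\em Let $\lambda_1\geq\cdots\geq\lambda_r$ be the eigenvalue functions of $P$. Assume that
\begin{equation}\label{eq:main}
\deg E=\int_X(\lambda_1+\cdots+\lambda_r),\qquad \deg F<\int_X(\lambda_1+\cdots+\lambda_{\rk F})
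\end{equation}
for all saturated subsheaves $F\subset E$ with $0<\rk F<r$. Then $E$ realizes $P$. If $E$ is indecomposable, the converse holds. In general, $E$ realizes $P$ if and only if $(E,P)$ is a direct sum of pairs satisfying \eqref{eq:main}.}

\bigskip

For scalar $P$, Theorem A is the theorem of Donaldson, Uhlenbeck--Yau and Li--Yau \cite{Don85,UY86,LY87}. Here no assumption is made on the signs or on the multiplicities of the eigenvalues, and $E$ need not be semistable or simple.

Let $\Ccal=\{\xi\in\R^r:\xi_1\geq\cdots\geq\xi_r\}$, with the dominance order $\preceq$. Let $\lambda(K_H):X\to\Ccal$ be the vector of eigenvalues of $K_H$, and let $\mu(E)=(\mu_1,\ldots,\mu_r)\in\Ccal$ be the Harder--Narasimhan type of $E$. The analogue of the moment polytope is
$$
\Delta(E):=\Big\{\int_X\lambda(K_H)\ :\ H \text{ a smooth metric on } E\Big\}\subset\Ccal .
$$

\medskip

{\bf Theorem B.} \ {\em The set $\Delta(E)$ is convex, and its closure is the polyhedron $\{\xi\in\Ccal:\xi\succeq\mu(E)\}$. For $1\leq p<\infty$, the $L^p$-closure of the set of functions $\lambda(K_H)$ is the convex set $\{\lambda\in L^p(X,\Ccal):\int_X\lambda\succeq\mu(E)\}$.}

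\bigskip

The inequality $\int_X\lambda(K_H)\succeq\mu(E)$ goes back to Atiyah and Bott \cite{AB83}. Theorem B says that, up to closure, it is the only constraint.

Finally, one may regard the mean curvature as a Hermitian form $H(K_H\cdot,\cdot)$, the Hermitian--Yang--Mills tensor.

\bigskip

{\bf Theorem C.} \ {\em Let $E$ be indecomposable, and let $B$ be a smooth Hermitian form on $E$. There exist a metric $H$ and a smooth automorphism $b$ of $E$ with $H(K_H\cdot,\cdot)=B(b\,\cdot,b\,\cdot)$ exactly in the following cases:
\begin{enumerate}
\item $B$ takes both a positive and a negative value;
\item $B\geq0$, $B\not\equiv0$ and $\mu_r>0$;
\item $B\leq0$, $B\not\equiv0$ and $\mu_1<0$;
\item $B\equiv0$ and $E$ is stable of degree $0$.
\end{enumerate}}

\medskip

Wang, Yang and Yau \cite{WYY26} proved that if one Hermitian--Yang--Mills tensor of $E$ is positive definite, then every positive definite $B$ is such a tensor, with $b=\Id$ and $H$ unique. Theorem C covers forms of every signature, at the price of the automorphism $b$. We make no claim about the equation with $b=\Id$ for indefinite $B$.

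\subsection*{Notation}

The form $\omega$ satisfies $\partial\db\omega^{n-1}=0$, where $n=\dim X\geq 1$. Integrals are taken for the probability measure proportional to $\omega^n$. On functions we set $\Box=\iL\db\partial$. Then $\int_X\Box v=0$, and $\Box v\geq0$ at a maximum of $v$. The norm of an endomorphism-valued $(1,0)$-form is given by $|a|^2=|a^*|^2=\iL\tr(a\wedge a^*)$.

For $\xi\in\R^r$ we write $S_k(\xi)=\xi_1+\cdots+\xi_k$. The relation $\xi\preceq\xi'$ means that $S_k(\xi)\leq S_k(\xi')$ for all $k$, with equality for $k=r$. If $A$ is self-adjoint, $\lambda(A)\in\Ccal$ is its spectrum and $S_k(A):=S_k(\lambda(A))$. By Ky Fan's principle, $S_k(A)$ is the maximum of $\tr(\pi A)$ over the orthogonal projections $\pi$ of rank $k$. In particular $S_k$ is subadditive.

If $h$ is a metric and $\gamma$ is $h$-self-adjoint and positive, $h\gamma$ denotes the metric $h(\gamma\cdot,\cdot)$. With $\partial_h$ the $(1,0)$-part of the Chern connection,
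\begin{equation}\label{eq:change}
K_{h\gamma}=K_h+\iL\,\db(\gamma^{-1}\partial_h\gamma).
\end{equation}

For $N>0$, put $\chi_N(t)=\int_0^Ne^{\tau t}d\tau$. For a self-adjoint section $s$, put
$$
q_N(s)=\big|\chi_N(\ad s)^{1/2}\,\db s\big|^2=\sum_{i,j}\chi_N(s_i-s_j)\,|(\db s)_{ij}|^2 ,
$$
where the entries are taken in an orthonormal eigenbasis of $s$, with eigenvalues $s_i$. We shall use two standard pointwise identities:
\begin{align}
\tr\big(s\,\iL\db\partial_hs\big)&=\tfrac12\Box|s|^2+|\db s|^2,\label{eq:linear}\\
\tr\big(s\,(K_{he^s}-K_h)\big)&=\tfrac12\Box|s|^2+q_1(s).\label{eq:nonlinear}
\end{align}
They follow from $\tr(s\,\db a)=\db\tr(sa)+\tr(a\wedge\db s)$, applied to $a=\partial_hs$ and to $a=e^{-s}\partial_he^s$. The latter has entries $\chi_1(s_j-s_i)(\partial_hs)_{ij}$.

\section{Stability relative to a dominant vector}\label{sec:stability}

\subsection{Degrees of subsheaves}

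We quote three classical results. See \cite{UY86,Sim88} for K\"ahler metrics and \cite{LY87,LT95,Bru01} for Gauduchon metrics.

\medskip

\noindent{\bf Chern--Weil formula.} A saturated subsheaf $F\subset E$ is a subbundle outside an analytic set of codimension at least two. If $\pi$ is the $H$-orthogonal projection onto this subbundle, then
\begin{equation}\label{eq:CW}
\deg F=\int_X\big(\tr(\pi K_H)-|\db\pi|^2\big).
\end{equation}

\noindent{\bf Uhlenbeck--Yau regularity.} Let $\pi$ be a $W^{1,2}$ endomorphism with $\pi=\pi^*=\pi^2$ and $(\Id-\pi)\db\pi=0$. Then $\pi$ is almost everywhere the projection onto a saturated coherent subsheaf.

\medskip

\noindent{\bf Harder--Narasimhan filtration.} The vector $\mu(E)$ lists the slopes of the semistable quotients of this filtration, each repeated according to its rank. Every subsheaf of rank $k$ has degree at most $S_k(\mu(E))$, with equality for the terms of the filtration.

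\subsection{$\xi$-stability}

From now on, a {\em proper subsheaf} is a saturated subsheaf $F\subset E$ with $0<\rk F<r$.

\begin{definition}
Let $\xi\in\Ccal$. The bundle $E$ is
\begin{itemize}
\item $\xi$-semistable if $\deg E=S_r(\xi)$ and $\deg F\leq S_{\rk F}(\xi)$ for all proper subsheaves $F$;
\item $\xi$-polystable if, moreover, every $F$ giving equality is a holomorphic direct summand;
\item $\xi$-stable if it is $\xi$-semistable and no $F$ gives equality.
\end{itemize}
\end{definition}

Thus \eqref{eq:main} says that $E$ is $\xi$-stable for $\xi=\int_X\lambda(P)$. Since $k\mapsto S_k(\xi)$ is concave, $E$ is $\xi$-semistable if and only if $\xi\succeq\mu(E)$.

Let $\agot(H)$ be the real vector space of holomorphic $H$-self-adjoint endomorphisms of $E$. Such an endomorphism has constant eigenvalues, so it splits $E$ holomorphically and orthogonally. We call $H$ {\em irreducible} when $\agot(H)=\R\,\Id$. On an indecomposable bundle, every metric is irreducible.

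\begin{proposition}\label{prop:necessary}
Let $H$ be a metric and $\xi=\int_X\lambda(K_H)$. Then $E$ is $\xi$-polystable. If $H$ is irreducible, $E$ is $\xi$-stable.
\end{proposition}

\begin{proof}
By \eqref{eq:CW} and Ky Fan's principle, $\deg F\leq S_{\rk F}(\xi)-\int_X|\db\pi|^2$. If $\deg F=S_{\rk F}(\xi)$, then $\pi$ is holomorphic outside a set of codimension at least two. By Hartogs' theorem it extends to an idempotent in $\agot(H)$, whose image is $F$.
\end{proof}

\section{A shifted Hermitian--Einstein equation}\label{sec:shifted}

This section is occupied by the proof of the next statement.

\begin{theorem}\label{th:majorized}
Let $\lambda:X\to\Ccal$ be continuous, with $S_r(\lambda)$ smooth. Assume that $E$ is $\xi$-stable for $\xi=\int_X\lambda$. Then $E$ has a smooth irreducible metric $H$ with $\lambda(K_H)\preceq\lambda$ at every point.
\end{theorem}

The equation that we solve is of the kind studied by Mundet i Riera \cite{Mun00} and L\"ubke--Teleman \cite{LT06}. We treat it directly, with the continuity method of \cite{UY86,LT95} and the limiting argument of Simpson \cite{Sim88}.

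\subsection{Kempf--Ness functions}

Let $h$ be an inner product on a complex vector space of dimension $r$, and let $0<k<r$. On the space of inner products $H=he^s$, consider the Kempf--Ness function \cite{KN79}
$$
\psi_k(H)=\log\tr\big(\textstyle\bigwedge^ke^{-s}\big).
$$
Take an orthonormal eigenbasis of $s$, with eigenvalues in {\em increasing} order $s_1\leq\cdots\leq s_r$. For $I\subset\{1,\ldots,r\}$, let $s_I=\sum_{i\in I}s_i$ and let $\pi_I$ be the coordinate projection. Set
$$
\Theta_k(s)=\frac{\sum_{|I|=k}e^{-s_I}\,\pi_I}{\sum_{|I|=k}e^{-s_I}}.
$$
This is minus the gradient of $s\mapsto\psi_k(he^s)$, so it depends smoothly on $s$. It commutes with $s$, so it is self-adjoint for both $h$ and $H$.

\begin{lemma}\label{lem:Theta}
\begin{enumerate}
\item $\tr\Theta_k(s)=k$, and $S_l(\Theta_k(s))\leq\min(k,l)$ for all $l$.
\item $\tr(s\,\Theta_k(s))\leq s_1+\cdots+s_k+2^r$.
\item Let $\eta\neq0$ be $H$-self-adjoint, and let a dot denote the derivative at $\tau=0$ along the path $He^{\tau\eta}$. Then $\tr(\eta\,\dot\Theta_k)\leq0$ and $\tr(\eta\,\dot s)>0$.
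\end{enumerate}
\end{lemma}

\begin{proof}
The first point holds because $\Theta_k(s)$ is a convex combination of projections of rank $k$. For the second, put $t_I=s_I-(s_1+\cdots+s_k)\geq0$. One of the $t_I$ vanishes, so $\sum t_Ie^{-t_I}/\sum e^{-t_I}\leq\sum t_Ie^{-t_I}\leq2^r$.

For the third, write $He^{\tau\eta}=he^{s(\tau)}$, so that $e^{s(\tau)}=e^se^{\tau\eta}$. We have
$$
\frac{d}{d\tau}\psi_k(He^{\tau\eta})=-\tr\big(\eta\,\Theta_k(s(\tau))\big).
$$
In an $H$-orthonormal eigenbasis of $\eta$, we find $\psi_k(He^{\tau\eta})=\log\sum_Ic_Ie^{-\tau\eta_I}$, where the $c_I>0$ are principal minors of $e^{-s}$. This is convex in $\tau$, whence $\tr(\eta\,\dot\Theta_k)\leq0$. In an $H$-orthonormal eigenbasis of $s$, we have $\dot s_{ij}=\eta_{ij}/\chi_1(s_j-s_i)$. Hence $\tr(\eta\,\dot s)=\sum|\eta_{ij}|^2/\chi_1(s_j-s_i)>0$.
\end{proof}

\subsection{The equation}

The gaps $d_k=\lambda_k-\lambda_{k+1}$ are only continuous, so we smooth them from below. For $0<\delta\leq1$, a {\em $\delta$-approximation} is a family of smooth functions $w_1,\ldots,w_{r-1}$ such that
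$$
\max(0,d_k-\delta)\leq w_k\leq d_k,\qquad w_k<d_k\ \text{ wherever } d_k>0 .
$$
Such families exist. Indeed, take $w_k=\beta(\tilde d_k)$, where $\tilde d_k$ is smooth with $|\tilde d_k-d_k|<\delta/4$, and $\beta$ is smooth with $\max(0,t-3\delta/4)\leq\beta(t)\leq\max(0,t-\delta/2)$. Put
$$
f=\frac1r\Big(S_r(\lambda)-\sum_kk\,w_k\Big),\qquad \lambda_i'=f+\sum_{k\geq i}w_k .
$$
The vector $\lambda-\lambda'$ has sum zero and gaps $d_k-w_k\in[0,\delta]$. Therefore $|\lambda_i-\lambda_i'|\leq r\delta$ and $\lambda'\preceq\lambda$. On the open set $\Omega=\{\lambda_1>\lambda_r\}$ this vector is nonzero, so
\begin{equation}\label{eq:strict}
S_l(\lambda')<S_l(\lambda)\quad\text{on }\Omega,\qquad 0<l<r.
\end{equation}

Choose any metric $h_1$ on $E$, and take $h=h_1\exp(K_{h_1})$ as reference metric. For an $h$-self-adjoint section $s$, let $\Theta(s)=f\,\Id+\sum_kw_k\Theta_k(s)$. By Lemma~\ref{lem:Theta},
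\begin{equation}\label{eq:Theta}
\lambda(\Theta(s))\preceq\lambda',\qquad |\Theta(s)|\leq C,\qquad \tr(s\,\Theta(s))\leq\sum_i\lambda_i's_i+C,
\end{equation}
with $C$ independent of $s$, of $\delta$ and of the approximation. For $0\leq\varepsilon\leq1$ we consider the equation
\begin{equation}\label{eq:shifted}
K_{he^s}+\varepsilon s=(1-\varepsilon)\,\Theta(s).
\end{equation}
When $\varepsilon=1$, it has the solution $s=-K_{h_1}$.

\subsection{A uniform estimate}

\begin{proposition}\label{prop:C0}
There exist $\delta$ and $C_0$ such that, for every $\delta$-approximation and every $\varepsilon\in(0,1]$, all smooth solutions of \eqref{eq:shifted} satisfy $\sup|s|\leq C_0$.
\end{proposition}

\begin{proof}
We first record some properties of a solution $s$. Integrating the trace of \eqref{eq:shifted} gives $\int_X\tr s=-\deg E$. By \eqref{eq:nonlinear} and \eqref{eq:Theta},
$$
\tfrac12\Box|s|^2+\varepsilon|s|^2\leq C|s| .
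$$
At a maximum of $|s|$, this gives $\varepsilon\sup|s|\leq C$. It also gives $\Box v\leq Cv$ for $v=1+|s|^2$. The local maximum principle for subsolutions \cite[Theorem~9.20]{GT01} then yields $\sup v\leq C'\int_Xv$.

Suppose that the proposition is false. We get $\frac1m$-approximations, with vectors $\lambda^{(m)}$ in place of $\lambda'$, and solutions $(\varepsilon_m,s_m)$ with $\sup|s_m|\to\infty$. Then $\varepsilon_m\to0$ and $\ell_m:=\|s_m\|_{L^2}\to\infty$, and the sections $u_m=s_m/\ell_m$ are uniformly bounded. Integrate \eqref{eq:nonlinear}, use \eqref{eq:Theta}, and divide by $\ell_m$. As $\ell\chi_1(\ell t)=\chi_\ell(t)$ increases with $\ell$, we obtain for $N\leq\ell_m$
\begin{equation}\label{eq:um}
\int_X\tr(K_hu_m)+\int_Xq_N(u_m)\leq(1-\varepsilon_m)\int_X\sum_i\lambda_i^{(m)}u_{m,i}+\frac{C}{\ell_m},
\end{equation}
where $u_{m,1}\leq\cdots\leq u_{m,r}$ are the eigenvalues of $u_m$.

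The case $N=1$ bounds $\db u_m$ in $L^2$. Since $u_m$ is self-adjoint, it is bounded in $W^{1,2}$. After extraction, $u_m\to u$ weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere. The limit is bounded, and satisfies $\|u\|_{L^2}=1$ and $\int_X\tr u=0$. Let $u_1\leq\cdots\leq u_r$ now denote its eigenvalues.

For fixed $N$, the operators $\chi_N(\ad u_m)^{1/2}$ converge boundedly almost everywhere. Hence $\chi_N(\ad u_m)^{1/2}\db u_m$ converges weakly in $L^2$ to $\chi_N(\ad u)^{1/2}\db u$. By lower semicontinuity of the norm, \eqref{eq:um} gives
$$
\int_X\tr(K_hu)+\int_Xq_N(u)\leq\int_X\sum_i\lambda_iu_i .
$$
When $N\to\infty$, $\chi_N(t)$ increases to $+\infty$ for $t\geq0$, and to $1/|t|$ for $t<0$. Therefore $(\db u)_{ij}=0$ almost everywhere on $\{u_i\geq u_j\}$, and
\begin{equation}\label{eq:limit}
\int_X\tr(K_hu)+\int_X\sum_{u_i<u_j}\frac{|(\db u)_{ij}|^2}{u_j-u_i}\leq\int_X\sum_i\lambda_iu_i .
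\end{equation}

In particular $\db\tr(u^l)=l\tr(u^{l-1}\db u)=0$ for all $l$, so the eigenvalues of $u$ are constant. Let $a_1<\cdots<a_\nu$ be the distinct ones. We have $\nu\geq2$, because $u\neq0$ and $\int_X\tr u=0$. For $\alpha<\nu$, let $b_\alpha=a_{\alpha+1}-a_\alpha$, and let $\pi_\alpha$ be the spectral projection of $u$ for the eigenvalues $\leq a_\alpha$. It is a polynomial in $u$, so it belongs to $W^{1,2}$, and
$$
(\db\pi_\alpha)_{ij}=
\begin{cases}
-(\db u)_{ij}/(u_j-u_i)&\text{if } u_i\leq a_\alpha<u_j,\\
0&\text{otherwise.}
\end{cases}
$$
Thus $(\Id-\pi_\alpha)\db\pi_\alpha=0$, and $\pi_\alpha$ defines a proper subsheaf $F_\alpha$. Moreover $u=a_\nu\Id-\sum b_\alpha\pi_\alpha$, and the second integrand in \eqref{eq:limit} equals $\sum b_\alpha|\db\pi_\alpha|^2$. With \eqref{eq:CW}, inequality \eqref{eq:limit} becomes
$$
a_\nu\deg E-\sum_\alpha b_\alpha\deg F_\alpha\ \leq\ a_\nu S_r(\xi)-\sum_\alpha b_\alpha S_{\rk F_\alpha}(\xi).
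$$
This contradicts $\xi$-stability.
\end{proof}

\subsection{A gradient estimate}

The following estimate is well known in the K\"ahler case, where it goes back to Donaldson \cite{Don85}. We give a proof that is valid for any Hermitian $\omega$.

\begin{lemma}\label{lem:C1}
A family of smooth metrics $H=he^s$ for which $s$ and $K_H$ are uniformly bounded is bounded in $C^1$.
\end{lemma}

\begin{proof}
Suppose that the first derivatives of a sequence $H_m$ have maximum $M_m\to\infty$, attained at points $x_m\to x$. Use a holomorphic frame near $x$, and coordinates in which $\omega$ is standard at $x$. The matrices $G_m(z)=H_m(x_m+z/M_m)$ are bounded together with their inverses and their first derivatives. By \eqref{eq:change} and interior $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}(\C^n)$ to a {\em non-constant} solution of
$$
\sum_a\partial_{\bar z_a}\big(G^{-1}\partial_{z_a}G\big)=0 .
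$$
It is smooth by elliptic regularity, and $G$, $G^{-1}$ are bounded. The equation gives
\begin{align*}
\sum_a\partial_{\bar z_a}\partial_{z_a}G&=\sum_a(\partial_{z_a}G)^*\,G^{-1}\,\partial_{z_a}G\ \geq0,\\
\sum_a\partial_{\bar z_a}\partial_{z_a}G^{-1}&=\sum_aG^{-1}(\partial_{z_a}G)\,G^{-1}(\partial_{z_a}G)^*\,G^{-1}\ \geq0 .
\end{align*}
So the mean of $G$ over a ball of radius $R$ increases to a limit $A$ as $R\to\infty$. Since $G$ is bounded, $A$ does not depend on the centre, and $G\leq A$ everywhere. Likewise the means of $G^{-1}$ tend to a matrix $A'$ with $G^{-1}\leq A'$. As $A-G\geq0$, the means of $|A-G|$ tend to $0$. The same is then true of $|A^{-1}-G^{-1}|$, so $A'=A^{-1}$. Hence $A\leq G\leq A$, and $G$ is constant, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:majorized}}

Fix $\delta$ as in Proposition~\ref{prop:C0}, and fix a $\delta$-approximation. Let $J\subset(0,1]$ be the set of $\varepsilon$ for which \eqref{eq:shifted} has a smooth solution. It contains $1$.

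We check that $J$ is open. All terms of \eqref{eq:shifted} are self-adjoint for $H=he^s$, so we may view it as an equation with values in Hermitian forms. Its linearization at a solution is identified with the operator
$$
\eta\longmapsto\iL\db\partial_H\eta+\varepsilon\dot s-(1-\varepsilon)\dot\Theta
$$
on $H$-self-adjoint sections. This operator has the symbol of a Laplacian, so its index is $0$. If $\eta$ is in the kernel, multiply by $\eta$, take the trace and integrate. Identity \eqref{eq:linear} and the third point of Lemma~\ref{lem:Theta} force $\eta=0$. The implicit function theorem in $C^{2,\alpha}$ and elliptic regularity now show that $J$ is open.

By Proposition~\ref{prop:C0} and Lemma~\ref{lem:C1}, the solutions with $\varepsilon\in(0,1]$ are bounded in $C^1$. In view of \eqref{eq:change}, $W^{2,p}$ and Schauder estimates bound them in every $C^k$. Hence $J=(0,1]$, and a subsequence converges as $\varepsilon\to0$ to a smooth solution of $K_H=\Theta(s)$. By \eqref{eq:strict} and \eqref{eq:Theta}, this metric satisfies
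\begin{equation}\label{eq:good}
\lambda(K_H)\preceq\lambda\ \text{ on } X,\qquad S_l(K_H)<S_l(\lambda)\ \text{ on }\Omega\quad(0<l<r).
\end{equation}

It remains to make $H$ irreducible. If $\Omega=\emptyset$, the entries of $\xi$ are equal. Then $E$ is stable in the usual sense, hence indecomposable, and we are done.

Otherwise, choose $H$ satisfying \eqref{eq:good} with $\dim\agot(H)$ minimal, and suppose that $a\in\agot(H)$ is not scalar. Its eigenvalues are constant, so it is scalar at no point. Since $H^0(X,\mathrm{End}\,E)$ has finite dimension, there is a finite set $Z\subset X$ such that any holomorphic endomorphism which is $H$-self-adjoint at the points of $Z$ lies in $\agot(H)$. Let $\eta$ be a traceless $H$-self-adjoint section, with compact support in $\Omega\setminus Z$, that does not commute with $a$. For small $\tau>0$, the metric $H'=He^{\tau\eta}$ still satisfies \eqref{eq:good}, because $\tr K_{H'}=\tr K_H$. We have $\agot(H')\subset\agot(H)$, since $H'=H$ on $Z$, and $a\notin\agot(H')$. This contradicts minimality. \qed

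\section{From dominance to equality}\label{sec:weak}

Here $h$ is an arbitrary metric on $E$, and $K=K_h$. The plan is the one that Kazdan and Warner \cite{KW75} used for scalar curvature: move the prescribed datum by a symmetry until it is close to a known curvature, then perturb. Their approximation takes place in the $L^p$ norm. This is not available to us, since conjugation preserves eigenvalues, and we use the weak topology instead.

\subsection{The weak closure of a unitary orbit}

\begin{proposition}\label{prop:oscillation}
Let $P$ be a smooth self-adjoint endomorphism with $\lambda(K)\preceq\lambda(P)$ everywhere. There are smooth unitary automorphisms $u_j$ of $(E,h)$ such that $u_jPu_j^{-1}\to K$ weakly in $L^2$.
\end{proposition}

\begin{proof}
Let $\Ocal$ be the set of conjugates of $P$ by {\em measurable} unitary sections. Such a section is $\exp(\sqrt{-1}\,b)$ with $b$ measurable, bounded and self-adjoint, and $b$ is almost everywhere a limit of smooth self-adjoint sections. By dominated convergence, the smooth conjugates of $P$ are $L^2$-dense in $\Ocal$. The weak topology is metrizable on bounded subsets of $L^2$. It is therefore enough to prove that $K$ is in the weak closure of $\Ocal$.

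This weak closure contains the convex hull of $\Ocal$, as in Lyapunov's convexity theorem. Indeed, take $P_1,\ldots,P_m\in\Ocal$ and weights $t_a\geq0$ with sum $1$. Cut $X$ into measurable pieces of diameter at most $1/j$, and divide each piece in the proportions $t_a$. This gives partitions $X=\bigsqcup_aX_{a,j}$ with $\mathbf{1}_{X_{a,j}}\to t_a$ in the weak-$*$ topology of $L^\infty$. The sections $\sum_a\mathbf{1}_{X_{a,j}}P_a$ belong to $\Ocal$ and converge weakly to $\sum_at_aP_a$.

Now let $A$ be a self-adjoint $L^2$ section. Matching ordered measurable eigenframes of $A$ and of $P$, we get $P'\in\Ocal$ with
$$
\tr(AP')=\sum_i\lambda_i(A)\lambda_i(P)\ \geq\ \sum_i\lambda_i(A)\lambda_i(K)\ \geq\ \tr(AK).
$$
The first inequality follows from $\lambda(K)\preceq\lambda(P)$ by Abel summation, and the second from Ky Fan's principle. By the Hahn--Banach theorem, $K$ lies in the closed convex hull of $\Ocal$.
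\end{proof}

\subsection{Openness for the weak topology}

\begin{proposition}\label{prop:open}
Assume that $h$ is irreducible. Let $Q_j$ be a uniformly bounded sequence of smooth self-adjoint endomorphisms, with $\int_X\tr Q_j=\deg E$, that converges to $K$ weakly in $L^2$. Then $E$ realizes $Q_j$ for all large $j$.
\end{proposition}

\begin{proof}
If $\gamma$ is positive, $\gamma^{1/2}$ is an isometry from $(E,h\gamma)$ to $(E,h)$. So it suffices to find a smooth positive $\gamma=\Id+\sigma$ with
\begin{equation}\label{eq:exact}
\gamma\,K_{h\gamma}=\gamma^{1/2}Q_j\,\gamma^{1/2}.
\end{equation}
Write $\{A,A'\}=AA'+A'A$ and $D_j=Q_j-K$. By \eqref{eq:change}, equation \eqref{eq:exact} reads
$$
L\sigma=D_j+\tfrac12\{\sigma,D_j\}+N_j(\sigma),
$$
where
\begin{align*}
L\sigma&=\iL\db\partial_h\sigma+\tfrac12[\sigma,K]=\tfrac12\iL(\db\partial_h-\partial_h\db)\sigma,\\
N_j(\sigma)&=\big(\gamma^{1/2}Q_j\gamma^{1/2}-Q_j-\tfrac12\{\sigma,Q_j\}\big)+\iL\big(\db\sigma\,\gamma^{-1}\wedge\partial_h\sigma\big).
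\end{align*}
All these terms are self-adjoint. For $\|\sigma\|_{C^1}\leq\frac12$ we have $\sup|N_j(\sigma)|\leq C\|\sigma\|_{C^1}^2$, with $C$ independent of $j$.

Fix $p>2n$. The operator $L:W^{2,p}\to L^p$ on self-adjoint sections has index $0$. By \eqref{eq:linear}, its kernel is $\agot(h)=\R\,\Id$. Since $\tr L\sigma=\Box\tr\sigma$, its image is contained in the hyperplane $\{v:\int_X\tr v=0\}$, hence equal to it. So there is a bounded operator $G:L^p\to W^{2,p}$ with
$$
LGv=v-\frac1r\Big(\int_X\tr v\Big)\Id .
$$
As an operator from $L^p$ to $C^1$, $G$ is compact. We claim that
$$
\kappa_j:=\sup_{\|\sigma\|_{C^1}\leq1}\big\|G\big(D_j+\tfrac12\{\sigma,D_j\}\big)\big\|_{C^1}\longrightarrow0 .
$$
Let $\sigma_j$ be any sequence in the unit ball of $C^1$. Every subsequence has a further subsequence that converges uniformly. Along it, $D_j+\frac12\{\sigma_j,D_j\}$ is uniformly bounded and tends weakly to $0$ in $L^2$, hence in $L^p$. Its image under the compact operator $G$ tends to $0$ in $C^1$. The claim follows.

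The map $T_j(\sigma)=G\big(D_j+\frac12\{\sigma,D_j\}+N_j(\sigma)\big)$ is continuous and compact on the closed $C^1$-ball of radius $R\leq\frac12$, and satisfies $\|T_j(\sigma)\|_{C^1}\leq\kappa_j+C'R^2$ there. Fix $R$ with $C'R\leq\frac12$. For large $j$, $T_j$ preserves the ball, and Schauder's theorem provides a fixed point $\sigma\in W^{2,p}$. For some $c\in\R$, it satisfies
$$
\gamma\,K_{h\gamma}=\gamma^{1/2}Q_j\,\gamma^{1/2}-c\,\Id ,
$$
and it is smooth by elliptic regularity. Multiply by $\gamma^{-1}$, take the trace and integrate. We get $\deg E=\deg E-c\int_X\tr\gamma^{-1}$. Hence $c=0$, and \eqref{eq:exact} holds.
\end{proof}

\section{The image of the moment map}\label{sec:image}

We begin with the precise forms of Theorems A and B.

\begin{theorem}\label{th:image}
\begin{enumerate}
\item If $E$ is $\xi$-stable for $\xi=\int_X\lambda(P)$, then $E$ realizes $P$.
\item $E$ realizes $P$ if and only if there are a holomorphic decomposition $E=\bigoplus E_a$ and a smooth orthogonal $P$-invariant decomposition $\Ebb=\bigoplus\Ebb_a$ such that each $E_a$ is smoothly isomorphic to $\Ebb_a$ and is $\xi^a$-stable for $\xi^a=\int_X\lambda(P|_{\Ebb_a})$.
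\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:convexity}
\begin{enumerate}
\item $\Delta(E)=\{\xi\in\Ccal: E\text{ is $\xi$-polystable}\}$.
\item $\Delta(E)$ is convex, with closure $\{\xi\in\Ccal:\xi\succeq\mu(E)\}$.
\item Let $1\leq p<\infty$. A function $\lambda\in L^p(X,\Ccal)$ is an $L^p$-limit of functions $\lambda(K_H)$ if and only if $\int_X\lambda\succeq\mu(E)$.
\end{enumerate}
\end{theorem}

An endomorphism with constant spectrum is the same thing as a smooth orthogonal splitting with a real number attached to each summand. So Theorem~\ref{th:image} contains the following extension of the Hermitian--Einstein existence theorem.

\begin{corollary}\label{cor:constant}
Let $E$ be indecomposable, and let the distinct entries of $\xi\in\Ccal$ have multiplicities $r_1,\ldots,r_m$. There is a metric with $\lambda(K_H)=\xi$ at every point if and only if $E$ is $\xi$-stable and its underlying smooth bundle is a sum of subbundles of ranks $r_1,\ldots,r_m$.
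\end{corollary}

\begin{example}
Let $E$ be the non-split extension of the trivial line bundle by itself on an elliptic curve. It is indecomposable, and the maximal degree of a line subbundle is $0$. Thus $E$ realizes every $P$ with $\int_X\tr P=0$, except those that are scalar at every point. Here $\Delta(E)=\{(t,-t):t>0\}$ is not closed.
\end{example}

Earlier work on non-scalar mean curvatures follows three directions. The first concerns the single point $\mu(E)$ of our polyhedron. Metrics whose spectrum approaches $\mu(E)$ were obtained by Bradlow \cite{Bra95} on curves, by Daskalopoulos--Wentworth \cite{DW04} and Sibley \cite{Sib15} on K\"ahler manifolds, and by Li--Zhang--Zhang \cite{LZZ21} and Chen--Li--Zhang--Zhang \cite{CLZZ26} on Gauduchon manifolds. Theorem~\ref{th:convexity} describes all the other spectra.

The second is the Hitchin--Kobayashi correspondence for extensions and filtrations, due to Bradlow--Garc\'ia-Prada \cite{BG95} and \'Alvarez-C\'onsul--Garc\'ia-Prada \cite{AG01}. It produces constant spectra from stable {\em holomorphic} filtrations of $E$. Corollary~\ref{cor:constant} needs no such filtration, and its condition is also necessary.

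The third is the prescribed Hermitian--Yang--Mills tensor problem of Wang, Yang and Yau \cite{WYY26}, continued with Fan \cite{FWYY26} and by Xiong--Yang--Yau \cite{XYY26}. There the datum is the form $H(K_H\cdot,\cdot)$. This fixes the signs of the eigenvalues of $K_H$, but their values depend on the unknown metric.

\subsection{Proof of Theorem~\ref{th:image}}

Assume that $E$ is $\xi$-stable. The function $\lambda(P)$ is continuous, and its sum $\tr P$ is smooth. Theorem~\ref{th:majorized} gives an irreducible metric $h$ with $\lambda(K_h)\preceq\lambda(P)$. Smoothly isomorphic Hermitian bundles are isometric, so we identify $\Ebb$ with $(E,h)$. By Proposition~\ref{prop:oscillation}, there are smooth unitary conjugates $Q_j=u_jPu_j^{-1}$ that converge weakly to $K_h$. They are uniformly bounded and have the same trace as $P$. By Proposition~\ref{prop:open}, $E$ realizes some $Q_j$. Composing the isometry with $u_j^{-1}$, we see that $E$ realizes $P$.

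In the second point, sufficiency follows by taking direct sums. Conversely, suppose that $gK_Hg^{-1}=P$. Write $(E,H)$ as an orthogonal holomorphic sum of bundles $E_a$ with irreducible metrics. The subbundles $\Ebb_a=g(E_a)$ are orthogonal and $P$-invariant, and Proposition~\ref{prop:necessary} gives the stability of each $E_a$. \qed

\subsection{Proof of Theorem~\ref{th:convexity}}

One inclusion in the first point is Proposition~\ref{prop:necessary}. For the other, fix a smooth function $\varphi\geq0$ of integral $1$, with compact support in a coordinate ball. We show by induction on the rank that a $\xi$-polystable bundle has a metric with $\lambda(K_H)=\varphi\,\xi$.

If $E$ is $\xi$-stable, apply Theorem~\ref{th:image} to $P=\varphi\,\mathrm{diag}(\xi)$, written in a unitary frame over the ball. Otherwise $E=F\oplus F'$, where $F$ has rank $0<k<r$ and degree $S_k(\xi)$. Apply the polystability of $E$ to the proper subsheaves of $F$, and to the sheaves $F\oplus F''$ with $F''$ proper in $F'$. A direct summand of $E$ contained in $F$, or in $F'$, is a direct summand of that bundle. Hence $F$ is $(\xi_1,\ldots,\xi_k)$-polystable and $F'$ is $(\xi_{k+1},\ldots,\xi_r)$-polystable. The sum of the metrics given by induction has spectrum $\varphi\,\xi$.

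Now let $\xi=t\xi'+(1-t)\xi''$, with $\xi',\xi''\in\Delta(E)$ and $0<t<1$. The bundle is $\xi$-semistable by linearity. A subsheaf that gives equality for $\xi$ also gives equality for $\xi'$, so it is a direct summand. Thus $\Delta(E)$ is convex. It is contained in the closed set $\{\xi\succeq\mu(E)\}$. Put $\rho=(r-1,r-3,\ldots,1-r)$. If $\xi\succeq\mu(E)$ and $t>0$, then $E$ is $(\xi+t\rho)$-stable. This identifies the closure.

In the third point, the condition is necessary by Proposition~\ref{prop:necessary}. Assume that it holds, and let $t>0$. Choose a self-adjoint $L^p$ endomorphism with spectrum $\lambda+t\rho$. Approximate it in $L^p$ by smooth self-adjoint $P_j$, corrected by small constants so that $\int_X\tr P_j=\deg E$. The spectrum is a Lipschitz function, so $\lambda(P_j)\to\lambda+t\rho$ in $L^p$. For large $j$ we then have $\int_XS_k(P_j)>S_k(\mu(E))$ for $0<k<r$, and $E$ realizes $P_j$. We conclude by letting $t\to0$. \qed

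\subsection{Proof of Theorem C}

Suppose that $H$ and $b$ exist. Since $E$ is indecomposable, it is $\xi$-stable for $\xi=\int_X\lambda(K_H)$. If $B\geq0$ and $B\not\equiv0$, then $\deg E>0$, and $\deg F<S_{\rk F}(\xi)\leq\deg E$ for all proper $F$. So the last Harder--Narasimhan quotient has positive degree, that is, $\mu_r>0$. If $B\leq0$ and $B\not\equiv0$, then $E$ and all its proper subsheaves have negative degree, so $\mu_1<0$. If $B\equiv0$, then $E$ is $0$-stable. Hence one of the four cases occurs.

Conversely, the fourth case is Theorem~\ref{th:image} with $P=0$. For the others, fix a metric $h$ and write $B=h(P_0\cdot,\cdot)$. It suffices to find a smooth positive endomorphism $a$ such that $P=aP_0a$ satisfies \eqref{eq:main}. Indeed, if $g$ is an isometry with $gK_Hg^{-1}=P$, then
$$
H(K_H\cdot,\cdot)=h(Pg\,\cdot,g\,\cdot)=B(ag\,\cdot,ag\,\cdot).
$$

For each sign $\pm$ taken by $B$, choose a ball $U_\pm$ and a smooth unit section $e_\pm$ over it with $\pm B(e_\pm,e_\pm)>0$. If both signs occur, we take the balls disjoint. Let $p_\pm$ be the projection onto $e_\pm$. Let $\varphi_\pm\geq0$ be smooth, with compact support in $U_\pm$ and $\int_X\varphi_\pm|B(e_\pm,e_\pm)|=1$. For $\varepsilon>0$ and $t_\pm\geq0$, define $a$ by
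$$
a^2=\varepsilon\,\Id+t_+\varphi_+p_++t_-\varphi_-p_- ,
$$
with $t_\pm=0$ if the sign does not occur. Let $0<k<r$. At each point, choose a projection $\pi$ of rank $k$ whose image contains $e_+$ over $U_+$ and is orthogonal to $e_-$ over $U_-$. It commutes with $a$, so $\tr(\pi P)=\varepsilon\tr(\pi P_0)+t_+\varphi_+B(e_+,e_+)$. We obtain
$$
\int_X\tr P=\varepsilon\int_X\tr P_0+t_+-t_-,\qquad \int_XS_k(P)\geq t_+-C\varepsilon ,
$$
where $C$ depends only on $P_0$. We always adjust $t_+-t_-$ so that the first integral is $\deg E$.

In the first case, take $\varepsilon=1$ and $t_+$ large. Then \eqref{eq:main} holds, because the degrees of subsheaves are bounded above. In the second case, $t_-=0$ and $t_+\to\deg E>0$ as $\varepsilon\to0$, while proper subsheaves have degree at most $\deg E-\mu_r$. In the third case, $t_+=0$ and $t_-\to-\deg E>0$, while proper subsheaves have degree at most $\mu_1<0$. In these two cases, \eqref{eq:main} holds for small $\varepsilon$. \qed

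\end{document}
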